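# The character of a theta lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(G,G')$ be an irreducible reductive dual pair over a local field of characteristic zero. We prove that integrating the character of any representation $\pi$ of $G$ against the character of the Weil representation, by Przebinda's Cauchy–Harish-Chandra integral, gives the alternating sum of the characters of the derived theta lifts of $\pi$. For type I pairs we deduce the character conjecture of Przebinda and Loke–Przebinda for all tempered representations, except that for $(\mathrm{Sp}_{2m},\mathrm O_{2m})$ we obtain it for discrete series. We also show that the conjecture, as originally stated, is false in general.

## 1. Introduction

Let $F$ be $\mathbb R$ or a finite extension of $\mathbb Q_p$. We regard complex groups as real groups. Let $W$ be a symplectic space over $F$, with Weil representation $\omega$. Thomas [T], following Howe, Maktouf and others, expressed its character through the Weil index $\gamma_\psi$:
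$$\operatorname{ch}_W(g)=\pm\,\gamma_\psi(1)^{\dim W-1}\,\gamma_\psi(\det(g-1))\,|\det(g-1)|^{-1/2}.$$

Over a finite field, the restriction of the Weil character to a dual pair $G\times G'$ is the kernel that carries characters of $G$ to the characters of their theta lifts. Over a local field the analogous integral needs regularization. Przebinda [P1] attached to each regular $\gamma\in G$ a distribution $C_\gamma$ on $G'$, the *Cauchy–Harish-Chandra integral*, recalled in §2. For elliptic $\gamma$ it is $\operatorname{ch}_W(\gamma g')$. Write $\Gamma$ for the set of regular conjugacy classes of $G$, with its Weyl measure.

**Conjecture** ([P1, Conjecture 2.18] over $\mathbb R$; [LP1] over $p$-adic fields). *Let $\operatorname{rank}G\le\operatorname{rank}G'$, and let $\pi$ be an irreducible representation occurring in the theta correspondence. If $G$ is an even orthogonal group, assume that $\operatorname{ch}_\pi$ is supported on $\mathrm{SO}$. Then $\int_\Gamma \operatorname{ch}_\pi(\gamma^{-1})\,C_\gamma\,d\gamma$ is the character of the big theta lift of $\pi$, on the Zariski identity component of $G'$.*

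### Previous results

Over $\mathbb R$, Bernon and Przebinda [BP] proved that the integral defines an invariant eigendistribution. The conjecture was known in three cases:

- for compact $G$;
- for unitary $\pi$ in the stable range (Przebinda [P2]);
- for discrete series of unitary groups of equal rank (Merino [Me]).

Over $p$-adic fields, Loke and Przebinda [LP2] proved it for unitary $\pi$ in the stable range, on a Zariski open subset of $G'$. In general even the convergence of the integral was part of the conjecture.

Separately, Adams, Prasad and Savin [APS] introduced the derived theta lifts
$$\Theta_i(\pi)=H_i(G,\omega\otimes\pi^\vee)$$
over $p$-adic fields. Here $\Theta_0(\pi)$ is the big theta lift. They computed the Euler characteristic for type II pairs. Chen–Zou [CZ] proved $p$-adic vanishing results under a genericity condition, and Droschl [Dr] computed higher lifts in type II. Geng–Xue [GX] proved finiteness for a smooth archimedean version.

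### New results

Over $\mathbb R$ we work, as in [Ho], with Harish-Chandra modules. Thus $\omega$ is the Fock model and $H_i(G,-)$ means $(\mathfrak g,K)$-homology. Let $\mathcal H(G)$ be the space of smooth compactly supported functions, required to be $K$-finite on both sides if $F=\mathbb R$.

**Theorem 1.** *Let $(G,G')$ be any irreducible dual pair, with no condition on the ranks, and let $\Psi\in\mathcal H(G')$.*

1. *The function $\gamma\mapsto C_\gamma(\Psi)$ is the orbital integral of a function in $\mathcal H(G)$.*
2. *For every $\pi$ of finite length, the $\Theta_i(\pi)$ have finite length and*
$$\sum_i(-1)^i\operatorname{tr}\Theta_i(\pi)(\Psi)=\int_\Gamma \operatorname{ch}_\pi(\gamma^{-1})\,C_\gamma(\Psi)\,d\gamma .$$
*The integral converges absolutely.*

In the range of the real conjecture the right side is a distribution by [BP]. The formula then extends by density to test functions that are not $K'$-finite.

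**Theorem 2.** *Let $(G,G')$ be of type I with $\operatorname{rank}G\le\operatorname{rank}G'$, and let $\pi$ be tempered. If $(G,G')=(\mathrm{Sp}_{2m},\mathrm O_{2m})$, assume that $\pi$ is square-integrable. Then $\Theta_i(\pi)=0$ for $i>0$. Hence the Conjecture holds for $\pi$.*

**Theorem 3.** *The Conjecture fails, even up to a scalar, for $(\mathrm{Sp}_2(\mathbb C),\mathrm O_2(\mathbb C))$ and the trivial representation.*

So Theorem 1 is the correct general form of the conjecture.

The function in Theorem 1(1) comes from the Hattori–Stallings trace of $\omega(\Psi)$, viewed as an endomorphism of a $G$-module. See [Da] for such traces on $p$-adic groups. The main problem is to compute its elliptic orbital integrals. Over $p$-adic fields we move up the Witt tower until $\omega(\Psi)$ factors through a free module, using Rallis's tower idea and Howe's notion of rank. Over $\mathbb R$ we prove an algebraic Lefschetz formula and then use analytic elliptic regularity.

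## 2. The kernel

### 2.1. Conventions and standard facts

Let $D$ be a division algebra over $F$, and let $V,V'$ be $D$-spaces of dimensions $n,n'$. In type I they carry Hermitian forms of opposite signs, $G$ and $G'$ are the isometry groups, and $W=V\otimes V'$. In type II, $G=\mathrm{GL}(V)$ and $G'=\mathrm{GL}(V')$. We write $|a|$ for the absolute value of the $F$-determinant of $a$.

We use the eightfold metaplectic cover, which splits canonically over the stabilizer of a Lagrangian. A subgroup of $\mathrm{Sp}(W)$ and its preimage are denoted by the same letter. The representation $\pi$ is genuine, and test functions transform under $\mu_8$ oppositely to the representations on which they act.

We use two standard facts.

**(F1)** Characters are locally integrable. This is due to Harish-Chandra; see [Bo], [Cl], [Li] for disconnected groups and covers.

**(F2)** A test function with zero trace in all irreducible representations has zero regular orbital integrals [Ka], [KR], [Li].

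### 2.2. The mixed model

In type I, write $V=X\oplus V_0\oplus X^*$, with $X$ isotropic of dimension $k$ and $\dim V_0=n_0$. Let $P=MN$ be the stabilizer of $X$, with $M=\mathrm{GL}(X)\times G_0$. Put $Y=\operatorname{Hom}(X,V')$ and $W_1=V_0\otimes V'$. Then $\omega$ is realized on functions $Y\to\omega_{W_1}$, with
$$(\omega(a,g_0;g')\varphi)(y)=|a|^{n'/2}\,\omega_{W_1}(g_0g')\,\varphi(g'^{-1}ya).\tag{2.1}$$

Let $y^\dagger y$ be the pullback to $X$ of the form on $V'$. The subgroup $Z\subset N$ that fixes $X^\perp$ pointwise acts by multiplication by $\psi(\langle b,y^\dagger y\rangle)$. The subspace $\operatorname{Hom}(V_0,X)\subset\mathfrak n$ acts at $y$ by the Heisenberg operators of $V_0\otimes y(X)$.

Let $Y_0$ be the set of injective $y$ with $y^\dagger y=0$. If it is nonempty, it is a single $G'$-orbit. In that case fix $y_0\in Y_0$ and use it to identify $X$ with $X'=y_0X$. Let $P'=(\mathrm{GL}(X')\times G_0')N'$ be the stabilizer of $X'$. Let $\omega_0$ be the Weil representation of $(G_0,G_0')$, with symplectic space $W_0$.

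Evaluating at $y_0$, and then at $0$ in the mixed model of $\omega_{W_1}$, gives an $N\times N'$-invariant map $\mathrm{ev}:\omega\to\omega_0$. Under $(a,a)\in\mathrm{GL}(X)\times\mathrm{GL}(X')$ it transforms by
$$|a|^{(n'+n_0)/2}=\delta_P(a)^{1/2}\,\delta_{P'}(a)^{1/2}.\tag{2.2}$$
Indeed, $\delta_P(a)=|a|^{n_0+k-1+2\eta}$, and similarly for $P'$, with $\eta+\eta'=1$. Here $\eta$ is $0$ for orthogonal groups, $1$ for symplectic groups, $\frac12$ for unitary groups, and $\frac14$ or $\frac34$ for quaternionic groups.

Type II fits the same notation. Take $X=V$, $P=G$, $G_0=1$, $W_1=0$, $y^\dagger y=0$, $G_0'=\mathrm{GL}(V'/X')$, and $\omega_0$ trivial. Formula (2.1) acquires the factor $|g'|^{-n/2}$, and $\mathrm{ev}$ transforms by $\delta_{P'}^{1/2}$.

We write $\tau\rtimes\sigma_0$ for normalized induction, and $f^P$ for the constant term. Thus $\operatorname{tr}(\tau\rtimes\sigma_0)(f)=\operatorname{tr}(\tau\boxtimes\sigma_0)(f^P)$.

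### 2.3. Restricting the Weil character

**Lemma 2.1.** *Let $H\subset\mathrm{Sp}(W)$ be an algebraic subgroup. Let $\nu$ be a smooth compactly supported measure on a coset $gH$ in the metaplectic group. Assume:*

$(*)$ *if $xw=\pm w$ for some $x\in\operatorname{supp}\nu$, and $\langle\xi w,w\rangle=0$ for all $\xi\in\mathfrak h$, then $w=0$.*

*Then the distribution $j\mapsto\int\operatorname{ch}_W(jx)\,d\nu(x)$ is smooth near $j=1$. Call its value there $\operatorname{ch}_W(\nu)$.*

*If $F$ is $p$-adic, then $\operatorname{ch}_W(\nu)=\operatorname{tr}(p_L\,\omega(\nu))$ for every sufficiently small lattice $L\subset W$. Here $p_L$ is the projection onto the vectors fixed by $L$ under the Heisenberg action.*

*Proof.* Let $F=\mathbb R$. The character is conjugation invariant and is killed by the annihilator of $\omega$. So its wave front set at $x$ consists of covectors $\xi\mapsto\pm\langle\xi w,w\rangle$ with $xw=\pm w$ (compare [P1]). By $(*)$, none of these is conormal to the fibres of integration. This gives smoothness.

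Let $F$ be $p$-adic. Fix a small lattice $L_1$. Let $Q_u$, for $u\in W/L_1^\perp$, be the projections onto its eigenspaces; they have finite rank. For $x$ in a compact set, $Q_u\omega(x)Q_u=0$ unless $\|xu-u\|\le C$.

For large $u$, and $\xi\in\mathfrak h$ with $\|\xi\|\le\varepsilon/\|u\|$, the element $\exp\xi$ acts on the image of $Q_u$ by $\psi(\pm\frac12\langle\xi u,u\rangle)$. It also fixes $\nu$ on the right. So $\omega(\nu)Q_u=0$ unless the linear form $\xi\mapsto\langle\xi u,u\rangle$ on $\mathfrak h$ has norm at most $C\|u\|$.

By homogeneity, compactness and $(*)$, these two inequalities bound $u$. Hence $\operatorname{tr}(Q_u\,\omega(j)\omega(\nu))$ vanishes outside a finite set of $u$, uniformly for $j$ near $1$. The sum over $u$ is locally constant in $j$ and represents the distribution. Finally, $p_L=\sum_{u\in L^\perp/L_1^\perp}Q_u$. ∎

### 2.4. Definition and descent

Call $\gamma\in G$ *regular* if its reduced characteristic polynomial is separable. Regular elements have full measure in every component of $G$. In type I, call a regular $\gamma$ *elliptic* if it preserves no nonzero isotropic subspace. Its centralizer is then compact.

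For elliptic $\gamma$, the coset $\gamma G'$ satisfies $(*)$. Indeed, a vector $w\in\operatorname{Hom}(V',V)$ as in $(*)$ has isotropic, $\gamma$-stable image. We set $C_\gamma(\Psi)=\operatorname{ch}_W(\gamma\Psi)$.

A general regular element has the form $\gamma=(a,\gamma_0)\in\mathrm{GL}(X)\times G_0$, with $\gamma_0$ elliptic. Decompose $X=\bigoplus X_j$ into irreducible $a$-modules. They are pairwise nonisomorphic, and in type I none is isomorphic to a constituent of $X^*$. The split part of the centralizer is $A=\prod_jF^\times$.

Put $O_\gamma(f)=\int_{G/A}f(x\gamma x^{-1})\,dx$. Define $d\gamma$ by the Weyl integration formula $\int_Gf=\int_\Gamma O_\gamma(f)\,d\gamma$. Let $Y^\bullet\subset Y$ be the set of maps that are nonzero on every $X_j$. Define
$$C_\gamma(\Psi)=\int_{Y^\bullet/A}\int_{G'}\Psi(g')\,|a|^{n'/2}\,\delta(y-g'^{-1}ya)\,\operatorname{ch}_{W_1}(\gamma_0g')\,dg'\,dy,\tag{2.3}$$
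with the extra factor $|g'|^{-n/2}$ in type II. The space $Y^\bullet/A$ is compact. The next proof shows that the integrand is well defined.

This is the kernel of [P1] and [LP1]. There one integrates the Weyl symbol of $\omega(-\gamma g')$ over the quotient of an open dense subset of $W=Y\oplus Y^*\oplus W_1$ by $A$. Integration over $Y^*\oplus W_1$ gives (2.3) with $-\gamma$ in place of $\gamma$. The translation by $-1$ accounts for the constant in the original statement [LP2, (9)].

Write $O_a$ for the orbital integral in the $\mathrm{GL}(X)$ variable. Put $d(\gamma)=\delta_P(\gamma)^{-1/2}|\det(1-\operatorname{Ad}\gamma\,|\,\mathfrak n)|$. The usual descent formula is
$$O_\gamma(f)=d(\gamma)^{-1}\,O_{\gamma_0}(O_af^P).\tag{2.4}$$

**Lemma 2.2.** *If $Y_0=\emptyset$, then $C_\gamma=0$. Otherwise*
$$C_\gamma(\Psi)=d(\gamma)^{-1}\,C_{\gamma_0}(O_a\Psi^{P'}),$$
*where $C_{\gamma_0}$ is the kernel for $(G_0,G_0')$.*

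*Proof.* Suppose $g'y=ya$ with $y\in Y^\bullet$. Then $y$ is injective, because the $X_j$ are irreducible and distinct. The form $y^\dagger y$ is $a$-invariant, hence zero. So $y\in Y_0$.

The map $y\mapsto y^\dagger y$ identifies the normal space of $Y_0$ with $\mathfrak z^*$, on which $1-a$ is invertible. Also $G'$ is transitive on $Y_0$. Hence the $\delta$-function is a smooth measure on the submanifold $\{g'y=ya\}$. The normal directions contribute the factor $|\det(1-\operatorname{Ad}\gamma|\mathfrak z)|^{-1}$.

The fibre of this submanifold over $y_0$ is $aG_0'N'$. An element of $\gamma_0aG_0'N'$ has no eigenvalue $\pm1$ on the isotropic subspace $V_0\otimes X'$ of $W_1$. This is because the constituents of $V_0$ are self-dual and those of $X$ are not. So $(*)$ for this coset follows from $(*)$ for $\gamma_0G_0'$. Taking the trace in the mixed model of $\omega_{W_1}$ gives
$$\operatorname{ch}_{W_1}(\gamma_0\,ag_0'u')=|a|^{n_0/2}\,|\det(1-\operatorname{Ad}\gamma\,|\,\mathfrak n/\mathfrak z)|^{-1}\operatorname{ch}_{W_0}(\gamma_0g_0')\qquad(u'\in N').$$

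By (2.2), the scalar factors multiply to $d(\gamma)^{-1}\delta_{P'}^{1/2}$. Now integrate over $Y_0/A$, using $Y_0=K'\,\mathrm{GL}(X')y_0$ with $K'$ compact and $G'=K'P'$, as in the computation of an induced character. The result is
$$d(\gamma)^{-1}\int_{\mathrm{GL}(X')/A}\int_{G_0'}\Psi^{P'}(mam^{-1},g_0')\operatorname{ch}_{W_0}(\gamma_0g_0')\,dg_0'\,dm.\qquad∎$$

## 3. Transfers, and reduction to elliptic elements

Write $\sigma=\pi^\vee$. Put $L_i(\sigma)=H_i(G,\omega\otimes\sigma)$ and $L(\sigma)=\sum_i(-1)^i[L_i(\sigma)]$. Call $f$ a *transfer* of $\Psi$ if
$$\operatorname{tr}\sigma(f)=\operatorname{tr}L(\sigma)(\Psi)\qquad\text{for all }\sigma\text{ of finite length.}$$

In the $p$-adic case we use Kudla's filtration [Ku], [MVW, Ch. 3], which comes from stratifying $\{y^\dagger y=0\}$ by the rank $j$ of $y$. It says that $\omega_N$ has successive quotients
$$R_j=\operatorname{Ind}_{Q_j\times P_j'}^{\mathrm{GL}(X)\times G'}\big(\xi_j\otimes C_c^\infty(\mathrm{GL}_j)\otimes\omega_{V_0,V_j'}\big).\tag{3.1}$$
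Here $Q_j$ stabilizes the kernel of $y$, and $P_j'$ stabilizes its image $X_j'$. Also $V_j'=X_j'^\perp/X_j'$, and $\xi_j$ is a positive character. The quotient $R_0$ is $|a|^{n'/2}\otimes\omega_{W_1}$. In type II this is the rank filtration.

We also use Bernstein's theorems [Be]: finitely generated smooth modules are Noetherian, are preserved by parabolic induction, and have finite resolutions by finitely generated projectives.

Let $R(G)=\mathcal H(G)$ in the $p$-adic case. In the real case let $R(G)$ be the algebra of $K$-finite distributions supported on $K$. Let $e\in R(G')$ be the idempotent of a compact open subgroup, or of a finite set of $K'$-types.

**Lemma 3.1.** *The $G$-module $e\omega$ has a finite resolution by finitely generated projectives.*

*Proof.* Let $F$ be $p$-adic. It suffices to prove finite generation. In type II this follows from (3.1).

In type I we induct on $n$. By (3.1), each Jacquet module $(e\omega)_N$ is finitely generated. The Jacquet functors and the cuspidal part are exact and jointly faithful. So it remains to show that the cuspidal part of $e\omega$ has finite length.

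By [MVW, Ch. 3, IV.4], the big lift of a cuspidal $\pi$ is zero or irreducible. In the second case it is a constituent of a representation induced from characters and the first occurrence $\pi_1$ of $\pi$ in the Witt tower. Moreover $\pi_1$ is cuspidal and determines $\pi$. If $e\Theta_0(\pi)\neq0$, then $\pi_1$ has bounded level. Only finitely many cuspidal representations have bounded level, so the cuspidal part has finite length.

Let $F=\mathbb R$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Grade the Fock model by polynomial degree. For $x\in\mathfrak p$ we have $\omega(x)=x^++x^-$, where $x^+$ is multiplication by a quadratic polynomial and $x^-$ has degree $-2$. The $x^+$ generate the ring of $K'$-invariant polynomials [Ho, §3]. So $e\omega$ is a finitely generated graded module over $S=S(\mathfrak p_{\mathbb C})$, where $\mathfrak p$ has degree $2$.

Take a finite graded $K$-equivariant free resolution $(S\otimes E_i,d_0)$. Lifting generators successively gives a resolution $(U(\mathfrak g)\otimes_{U(\mathfrak k)}E_i,d)$ whose differential has leading term $d_0$. ∎

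Lemma 3.1 shows that $L_i(\sigma)$ is admissible. Resolving $\sigma$ instead, and applying the lemma with $G$ and $G'$ exchanged, shows that $L_i(\sigma)$ is finitely generated. So it has finite length. It vanishes for large $i$.

**Lemma 3.2.** *Every $\Psi\in R(G')$ has a transfer in $R(G)$.*

*Proof.* Choose $e$ with $\Psi=e\Psi e$. Lift $\omega(\Psi)$ to endomorphisms $a_i$ of the terms of the resolution. Each term is a summand of a module induced from a finite-dimensional representation $E_i$ of a compact subgroup $J$, where $J=K$ if $F=\mathbb R$. So we can write
$$(a_i\varphi)(x)=\int_G F_i(x^{-1}z)\varphi(z)\,dz,\qquad F_i\in R(G)\otimes\operatorname{End}E_i.$$
On the coinvariants $(E_i\otimes\sigma)^J$, this operator acts by $\int F_i(g)\otimes\sigma(g)\,dg$. By the Hopf trace formula, $f=\sum_i(-1)^i\operatorname{tr}F_i$ is a transfer. ∎

Theorem 1 will follow from three propositions.

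**Proposition A.** *We have $L(\tau\rtimes\sigma_0)=\tau\rtimes L(\sigma_0)$ if $Y_0\ne\emptyset$, and $L(\tau\rtimes\sigma_0)=0$ otherwise.*

**Proposition B.** *Every $\Psi\in\mathcal H(G')$ has a transfer $f\in\mathcal H(G)$.*

**Proposition C.** *For such $f$, and elliptic $\gamma$, we have $O_\gamma(f)=C_\gamma(\Psi)$.*

*Proof of Theorem 1.* Let $f$ be a transfer of $\Psi$, and let $\gamma=(a,\gamma_0)$ be regular. If $Y_0=\emptyset$, then $f^P$ has zero traces, and $O_\gamma(f)=0=C_\gamma(\Psi)$.

Otherwise fix $\sigma_0$. By Proposition A, the two functions
$$m\mapsto\operatorname{tr}\sigma_0(f^P(m,\cdot)),\qquad m\mapsto\operatorname{tr}L(\sigma_0)(\Psi^{P'}(m,\cdot))$$
on $\mathrm{GL}(X)$ have the same traces. By (F2) they have the same orbital integrals. Thus $O_af^P$ is a transfer of $O_a\Psi^{P'}$ for the pair $(G_0,G_0')$.

Apply Proposition C to that pair; it is trivial when $G_0=1$. Together with (2.4) and Lemma 2.2, it gives $O_\gamma(f)=C_\gamma(\Psi)$. This is (1). Part (2) follows from (F1) and the Weyl integration formula for $\operatorname{tr}\sigma(f)$. ∎

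In proving Proposition A we may take $\tau$ irreducible. We may also replace it by $\tau_s=\tau|\cdot|^s$, with $\operatorname{Re}s$ large and $s$ outside a countable set. We call such $s$ *generic*. This is allowed because, by Lemma 3.2, the traces of $\Psi\in R(G')$ on both sides are entire in $s$, and these traces determine a virtual representation.

## 4. The $p$-adic case

Proposition B is Lemma 3.2.

For Proposition A (compare [APS]), Shapiro's lemma gives
$$L_*(\tau_s\rtimes\sigma_0)=H_*\big(M,\;\omega_N\,\delta_P^{-1/2}\otimes(\tau_s\boxtimes\sigma_0)\big).$$
If $j<k$, the factor $\mathrm{GL}_{k-j}$ of $Q_j$ acts in (3.1) by a fixed character. By cuspidal support, $R_j$ contributes nothing for generic $s$. By (2.2), $R_k\delta_P^{-1/2}$ is the normalized induction from $P'$ of the regular bimodule $C_c^\infty(\mathrm{GL}(X))$ tensored with $\omega_0$. It contributes $\tau_s\rtimes L_i(\sigma_0)$ in degree $i$. This proves Proposition A.

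The rest of this section proves Proposition C. We use Casselman's theorem [Ca] in the following form.

**(F3)** Let $z\in\mathrm{GL}(X)$ be a scalar uniformizer, so that $z$ contracts $N$. Let $J$ be a small congruence subgroup with Iwahori factorization, and let $u\in C_c^\infty(M)$ be $(J\cap M)$-biinvariant. For large $m$, the function $[z^mu]:=e_J*z^mu*e_J$ is the average of the $J$-conjugates of the measure $z^mu$. Moreover $\operatorname{tr}\sigma([z^mu])=\operatorname{tr}\sigma_N(z^mu)$ for all admissible $\sigma$.

In particular, $[z^mu]$ vanishes on elliptic elements.

Fix an elliptic $\gamma$, and put $E(\Psi)=O_\gamma(f)-C_\gamma(\Psi)$, where $f$ is a transfer of $\Psi$. By (F2), $E$ is a well-defined invariant distribution on $G'$. We must show that $E=0$.

Enlarge $V'$ to $V''=X''\oplus V'\oplus X''^*$, with $\dim X''=n$. Denote the corresponding objects by $G''$, $P''=M''N''$, $Z''$, $\omega''$, $L''$ and $E''$. Then
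$$\omega''=C_c^\infty(Y'')\otimes\omega,\qquad Y''=\operatorname{Hom}(X'',V).$$
Let $\chi(a)=|a|^{n/2}$ on $\mathrm{GL}(X'')$.

A function $\beta\in C_c^\infty(Z'')$ acts on $\omega''$ by multiplication by $\hat\beta(y^\dagger y)$. Let $I\subset\mathcal H(G'')$ be the span of the products $\Psi_1*\beta*\Psi_2$ for which $\hat\beta$ is supported on nondegenerate forms.

### Step 1. $E''$ vanishes on $I$

By invariance, it suffices to treat $\Phi=\beta*\Phi*\beta$, where $\hat\beta$ is the indicator function of a compact open set $B$ of nondegenerate forms.

The closed set $Y_B=\{y:y^\dagger y\in B\}$ consists of isomorphisms $X''\to V$. It is a principal $G$-bundle over a compact totally disconnected space $B_0$, so $Y_B\cong G\times B_0$. Hence the direct summand $\beta\omega''$ is the free module $C_c^\infty(G)\otimes\mathcal V$, where $\mathcal V=C^\infty(B_0)\otimes\omega$.

By Lemma 3.1, both $\omega''(\Phi)$ and its adjoint have finitely generated image. So $\omega''(\Phi)$ has a kernel $F(x^{-1}x')$, with $F\in C_c^\infty(G)\otimes\operatorname{End}\mathcal V_0$ for a finite-dimensional orthogonal summand $\mathcal V_0\subset\mathcal V$. As in Lemma 3.2, $\operatorname{tr}F$ is a transfer of $\Phi$.

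Now compute $C_\gamma(\Phi)$ by Lemma 2.1, using a product lattice in $Y''\oplus Y''^*\oplus W$. Its second factor acts by the indicator function $1_\Lambda$ of a large lattice $\Lambda\subset Y''$. Since $\Lambda\cap Y_B$ is compact, $1_\Lambda\,\omega''(\gamma\Phi)$ has finite rank. Shrinking the other two factors gives
$$C_\gamma(\Phi)=\operatorname{tr}\big(1_\Lambda\,\omega''(\gamma\Phi)\big)=\int_G\operatorname{tr}\big(1_\Lambda(x,\cdot)\,F(x^{-1}\gamma x)\big)\,dx.$$
As $\gamma$ is elliptic, $x\mapsto F(x^{-1}\gamma x)$ has compact support. For large $\Lambda$ the integral is therefore $O_\gamma(\operatorname{tr}F)$.

### Step 2. $E''$ determines $E$

We claim that, for $h\in C_c^\infty(\mathrm{GL}(X''))$ and large $m$,
$$E''([z^mh\otimes\Psi])=\chi(z^mh)\,E(\Psi).\tag{4.1}$$

First consider $C_\gamma$. By (F3) and invariance, we may replace $[z^mh\otimes\Psi]$ by the measure $z^mh\otimes\Psi$ on $M''$. Condition $(*)$ holds for its translate by $\gamma$, because for large $m$ all $\pm1$-eigenvectors lie in $W$. The trace in Lemma 2.1 factors over $C_c^\infty(Y'')\otimes\omega$. For small $a$, the first factor is
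$$\chi(a)\,|\det(1-\gamma^{-1}\otimes a)|^{-1}=\chi(a).$$
So we obtain $\chi(z^mh)\,C_\gamma(\Psi)$.

Next consider the transfer. By (F3), the trace of $[z^mh\otimes\Psi]$ on $L''(\sigma)$ is the trace of $z^mh\otimes\Psi$ on its Jacquet module. We compute this from the filtration (3.1) of $\omega''_{N''}$. The term $R_0=\chi\otimes\omega$ contributes $\chi(z^mh)\operatorname{tr}\sigma(f)$.

For $j\geq1$, the term $R_j$ is induced from a parabolic subgroup $(\mathrm{GL}_j\times G_j)N_j$ of $G$. By Shapiro's lemma it contributes
$$c_j^m\operatorname{tr}\sigma_{N_j}(z^mh_j\otimes f_j).$$
Here $c_j$ is a constant, and $f_j$ is a transfer of $\Psi$ to $G_j$. The function $h_j\in C_c^\infty(\mathrm{GL}_j)$ is obtained from the constant term $h^{Q_j}$ by twisting by a character and integrating over $\mathrm{GL}_{n-j}$. None of these depends on $m$ or $\sigma$. The positive power $z^m$ appears because the pair of scalars $(z,z)$ fixes every $y$ with image in the given isotropic subspace of $V$.

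By (F3) for $G$, the function
$$\chi(z^mh)\,f+\sum_{j\ge1}c_j^m\,[z^mh_j\otimes f_j]$$
is therefore a transfer of $[z^mh\otimes\Psi]$. The terms with $j\ge1$ vanish on elliptic elements. This proves (4.1).

### Step 3. Reaching the ideal $I$

Given $\Psi$, fix $J\subset G''$ as in (F3), with $\Psi$ biinvariant under $J\cap G'$. Let $\Pi=\mathcal H(G'')/I$, viewed as a left module. Let $v\in\Pi$ be the class of $e_J$, and let $\bar v$ be its image in $\Pi_{N''}$.

**Claim.** *There is $h\in C_c^\infty(\mathrm{GL}(X''))$ with $h\bar v=0$ and $\chi(h)\ne0$.*

Suppose not. Then $h\bar v\mapsto\chi(h)$ is a well-defined equivariant functional on the $\mathrm{GL}(X'')$-module generated by $\bar v$. Let $U\subset\mathrm{GL}(X'')$ be the upper unipotent subgroup. Let $T_0\cong\mathbb Z^n$ be the group of diagonal matrices whose entries are powers of the uniformizer.

The $T_0$-module of functions $\chi\cdot(\text{polynomial on }\mathbb Z^n)$ is injective, and taking $U$-coinvariants is exact. So we can extend our functional to a $T_0$-map from $\Pi_{N''U}$ to this module. Evaluating at $1$ gives a nonzero $N''U$-invariant functional $\lambda$ on $\Pi$ such that $t\mapsto\lambda(tv')/\chi(t)$ is a polynomial for each $v'\in\Pi$.

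Let $G^\sharp$ be the isometry group of $X''\oplus X''^*$, and let $w\in G^\sharp$ exchange the two summands. Extend $\chi$ to $G^\sharp$ by the Iwasawa decomposition. Choose $v'$ with $\lambda(wv')\ne0$, and put $\phi(b)=\lambda(wbv')$ for $b\in Z''$. Then, for some $C$ and $r$,
$$|\phi(b)|\le C\,\chi(wb)\log^r(2+\|b\|).$$

The integral $\int_{Z''}\chi(wb)^{2+\varepsilon}\,db$ converges for every $\varepsilon>0$. Indeed, it is a standard intertwining integral for a principal series with normalized exponents
$$n+\tfrac{n\varepsilon}2-(n-i+\eta'),\qquad 1\le i\le n.$$
These are all positive because $\eta'\le1$, so the parameter is positive on every coroot of $Z''$. Since $\chi(wb)^{-1}$ grows at most polynomially, it follows that
$$\int_{\|b\|\le R}|\phi|^2=O(R^\varepsilon)\qquad\text{for all }\varepsilon>0.$$

On the other hand, the Fourier transform of $\phi$ has compact support. By the definition of $I$, it is supported on degenerate forms. So the Fourier transform of $\phi\,1_{\|b\|\le R}$ is supported within distance $O(R^{-1})$ of a compact part of a hypersurface. That set has volume $O(R^{-c})$ for some $c>0$. By Cauchy–Schwarz and Plancherel,
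$$|\phi(0)|^2=O(R^{-c+\varepsilon}).$$
Hence $\phi(0)=0$, a contradiction. This proves the Claim.

Averaging, we may take $h$ biinvariant under $J\cap\mathrm{GL}(X'')$. The vector $(h\otimes\Psi)v$ maps to zero in $\Pi_{N''}$, so averaging over a large compact subgroup of $N''$ kills it. Hence $e_Jz^m(h\otimes\Psi)v=0$ for large $m$. This says that $[z^mh\otimes\Psi]\in I$. Step 1 and (4.1) now give $E(\Psi)=0$. ∎

## 5. The real case

Fix positive definite forms on $V$ and $V'$ that are compatible with $K$ and $K'$. Write $y^*$ for the adjoint with respect to these forms. In the mixed model,
$$\omega=\mathbb C[Y]\,\varphi_0\otimes\omega_{W_1},\qquad\varphi_0(y)=\exp(-\operatorname{tr}y^*y).$$

### 5.1. Proof of Proposition A

By Shapiro's lemma,
$$L_*(\tau_s\rtimes\sigma_0)=H_*\big(\mathfrak m+\mathfrak n,\,K\cap M;\ \omega\,\delta_P^{-1/2}\otimes(\tau_s\boxtimes\sigma_0)\big).\tag{5.1}$$
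Let $K_X=K\cap\mathrm{GL}(X)$. Let $\mathcal S$ be the space of self-adjoint endomorphisms of $X$, and let $\Delta$ be the determinant on $\mathcal S$. We also write $\Delta$ for its pullback under $y\mapsto y^*y$.

**Step 1. For generic $s$, replacing $\omega$ by $\omega[\Delta^{-1}]$ does not change (5.1).**

Consider the $(\mathfrak{gl}(X),K_X)$-module $B=\mathbb C[\mathcal S]\exp(-\operatorname{tr})$. The degree-raising part of the action of $x\in\mathcal S$ is multiplication by the linear form $\operatorname{tr}(x\,\cdot)$, up to a nonzero scalar. So each $\Delta^{-j}B$ is isomorphic to $U(\mathfrak{gl}(X))\otimes_{U(\mathfrak k_X)}\mathbb C$.

Let $E$ be a finite-dimensional algebraic representation. The homology of $\Delta^{-j}B\otimes E\otimes\tau_s$ is then $(E\otimes\tau_s)^{K_X}$, in degree zero. The inclusion $\Delta^{-j}B\subset\Delta^{-j-1}B$ acts on this space through an element of the enveloping algebra whose leading symbol is a nonzero multiple of $\Delta$. Since $\Delta(1)\neq0$, this action is a polynomial in $s$ with nonzero scalar leading coefficient. It is invertible for generic $s$.

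Now resolve $\mathbb C[Y]$ equivariantly over $\mathbb C[\mathcal S]$ by countable sums of modules $\mathbb C[\mathcal S]\otimes E$. We find that
$$\mathbb C[Y]\varphi_0\to\mathbb C[Y][\Delta^{-1}]\varphi_0$$
induces an isomorphism on $\mathrm{GL}(X)$-homology after tensoring with $\Lambda^*\mathfrak n\otimes\tau_s$. The Hochschild–Serre spectral sequence completes this step.

**Step 2. The $\mathfrak n$-homology of $\omega[\Delta^{-1}]$.**

On the complex variety $\{\Delta\neq0\}\subset Y_{\mathbb C}$, each $y$ has a left inverse. So $y\mapsto y^\dagger y$ is a smooth morphism there. The $\mathfrak z$-homology is therefore concentrated in degree zero, and is given by restriction to
$$\mathcal Z=\{y\in Y_{\mathbb C}:\ \Delta\ne0,\ y^\dagger y=0\}.$$

We claim that $\mathcal Z$ is homogeneous under $K'_{\mathbb C}\times\mathrm{GL}(X)_{\mathbb C}$, and is empty if $Y_0$ is empty. Using $\mathrm{GL}(X)_{\mathbb C}$, we may assume $y^*y=1$.

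Write the real part of the form on $V'$ as $(u,Jv)$, where $(\,,)$ is the positive form and $J^2=\pm1$. Then $K'$ is the unitary group of $V'$ as a module over the semisimple algebra $\mathcal B=D\oplus DJ$. In type II take $\mathcal B=D$. The equations $y^*y=1$ and $y^\dagger y=0$ say that the extension $\mathcal B\otimes_DX\to V'$ is an isometric embedding.

By Witt's theorem, the complex isometric embeddings form a single $K'_{\mathbb C}$-orbit. If one exists, comparing multiplicities of simple $\mathcal B$-modules shows that a real one exists. This proves the claim. It also proves Proposition A when $Y_0=\emptyset$.

The Koszul complex of $\mathfrak n/\mathfrak z$ on $\mathbb C[\mathcal Z]\otimes\omega_{W_1}$ is $\mathbb C[\mathcal Z]$-linear and equivariant. So its homology can be computed on the fibre at $y_0$. There $\mathfrak n/\mathfrak z$ acts by the linear coordinates of the mixed model of $\omega_{W_1}$. The homology of the fibre is $\omega_0$, in degree zero.

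Thus the $\mathfrak n$-homology lies in degree zero. As a $K'$-module it is induced from the $K'\cap M'$-module
$$\mathbb C[\mathrm{GL}(X)]\,\varphi_0\otimes\omega_0.$$
The map to this module is built from $\mathrm{ev}$, so it is also equivariant for the Lie algebra of $P'$. By Frobenius reciprocity, the homology is the corresponding parabolically induced $(\mathfrak g',K')$-module. By (2.2), after normalization the two copies of $\mathrm{GL}(X)$ act by translations on $|\cdot|^c\,\mathbb C[\mathrm{GL}(X)]\varphi_0$, for some real $c$.

**Step 3. For generic $s$, the homology of $|\cdot|^c\,\mathbb C[\mathrm{GL}(X)]\varphi_0\otimes\tau_s$ is $\tau_s$, in degree zero.**

Shifting $s$, we may take $c=0$. By Step 1 we may also compute this homology with $\mathbb C[\operatorname{End}X]\varphi_0$. On that space the Godement–Jacquet integral
$$\varphi\otimes v\mapsto\int\varphi(g)\,\tau_s(g)v\,dg$$
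converges. It gives an equivariant map from $H_0$ to $\tau_s$.

It suffices to check the assertion after tensoring with a homogeneous polynomial representation $E$ and taking left $K_X$-invariants. Indeed, every $K_X$-type occurs in such an $E$. We have
$$(\mathbb C[\mathrm{GL}(X)]\varphi_0\otimes E)^{K_X}\cong B[\Delta^{-1}]\otimes E.$$
So the homology becomes $(E\otimes\tau_s)^{K_X}$, in degree zero. The map becomes the endomorphism $\int\varphi_0(g)(E\otimes\tau_s)(g)\,dg$ of this finite-dimensional space.

As $s\to+\infty$, the measure concentrates on $K_X$ modulo positive scalars. After division by a scalar, the endomorphism therefore tends to the identity. Its determinant is a nonzero holomorphic function of $s$, which proves Step 3.

The three steps give $L_i(\tau_s\rtimes\sigma_0)\cong\tau_s\rtimes L_i(\sigma_0)$ for generic $s$. ∎

### 5.2. Proof of Proposition B

We use the invariant Paley–Wiener theorem [CD]; see [DM] for disconnected groups and [Li, IV] for metaplectic groups. It says that a linear form on the Grothendieck group is of the form $\sigma\mapsto\operatorname{tr}\sigma(f)$, with $f\in\mathcal H(G)$, if two conditions hold:

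- it vanishes on the irreducible modules that contain no $K$-type from a fixed finite set;
- it is a Paley–Wiener function of $(s_i)$ on each family $\tau_{1,s_1}\times\dots\times\tau_{r,s_r}\rtimes\sigma_0$.

For $\sigma\mapsto\operatorname{tr}L(\sigma)(\Psi)$, the first condition follows from Lemma 3.1. The second follows from Proposition A. ∎

For fixed $e$, consider the map that sends $\Psi\in C_c^\infty(G')$ to a transfer of $e\Psi e$, taken modulo functions with zero traces. Its graph is closed. So it is continuous, by the closed graph theorem for LF-spaces.

### 5.3. An algebraic Lefschetz formula

Let $\gamma\in K$ be elliptic. Its centralizer is compact, so $\gamma$ fixes no nonzero vector of $\mathfrak p$. For the same reason, $(x,k)\mapsto x^{-1}\gamma xk$ is a proper submersion $G\times K\to G$. Hence, on functions with fixed right $K$-types, $O_\gamma$ is integration against a smooth function. In particular it extends to $R(G)$.

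For an operator $a$ on a graded space with finite-dimensional pieces, write $a_{dd}$ for its diagonal blocks. Put
$$\operatorname{Tr}_q(a)=\sum_dq^d\operatorname{tr}a_{dd}.$$

**Lemma 5.1.** *Each $\Psi\in eR(G')e$ has a transfer $f\in R(G)$ with*
$$O_\gamma(f)=\lim_{q\to1^-}\operatorname{Tr}_q\big(\omega(\gamma\Psi)\big).$$

*Proof.* Use the resolution from Lemma 3.1, and the $a_i$ and $f$ from Lemma 3.2. Identify $C_i=U(\mathfrak g)\otimes_{U(\mathfrak k)}E_i$ with $S\otimes E_i$ by symmetrization. Put $C_{-1}=e\omega$.

Call a linear map between these graded $S$-modules *tame* if the degrees of its homogeneous components are bounded above, and each component is a differential operator over $S$ in Grothendieck's sense. Tame maps are closed under composition. A tame map of the form $1+(\text{lower degree})$ has a tame inverse.

**(a) The maps $\omega(\Psi)$, $a_i$ and $d$ are tame.**

The operator $\omega(\Psi)$ is built from the Weyl algebra and from $K'$, which commutes with $S$. So it is tame.

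For $i\ge0$, the space $C_i$ consists of the distributions supported at the origin of a homogeneous bundle on $G/K\cong\mathfrak p$. A $(\mathfrak g,K)$-map between two such spaces is an invariant differential operator. Its Taylor expansion at $0$ shows that it is tame.

For the augmentation $C_0\to C_{-1}$, expand $\exp(x^++\hbar x^-)v$ by Duhamel's formula. Since $\operatorname{ad}x^+$ is nilpotent on $x^-$, the coefficient of $\hbar^j$ is $\exp(x^+)Q_j(x)$, with $Q_j$ polynomial in $x\in\mathfrak p$. This says exactly that the component of degree $-2j$ is a differential operator.

**(b) Traces on free modules.**

Diagonalize $\gamma$ on $\mathfrak p_{\mathbb C}$. For a tame operator $a$ on $S\otimes E$, summing geometric series shows that $\operatorname{Tr}_q(\gamma a)$ is a rational function. Up to a power of $q$, its denominator is a power of $\det(1-q^2\gamma\,|\,\mathfrak p)$. So it is regular at $q=1$.

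If $a$ and $b$ are homogeneous of opposite degrees, then $\operatorname{Tr}_q(\gamma ab)$ and $\operatorname{Tr}_q(b\gamma a)$ differ by a power of $q$. Hence, for all tame $a$ and $b$,
$$\operatorname{Tr}_1(\gamma ab)=\operatorname{Tr}_1(b\gamma a).\tag{5.2}$$

The number $O_\gamma(\operatorname{tr}F_i)=\int\operatorname{tr}F_i(x^{-1}\gamma x)\,dx$ is the integral of the kernel of $\gamma a_i$ over the diagonal of $G/K$. This is the flat trace of Atiyah–Bott [AB]. It depends only on a finite jet of $a_i$ at the unique fixed point $0$, and it also satisfies (5.2).

On scalar polynomial differential operators, (5.2) determines a functional from its value at $a=1$. To see this, take $b$ to be a coordinate or a derivative that is an eigenvector of $\gamma$, and induct on the total order. At $a=1$, both the flat trace and $\operatorname{Tr}_1$ equal $\det(1-\gamma|\mathfrak p)^{-1}$. Therefore
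$$O_\gamma(f)=\sum_i(-1)^i\operatorname{Tr}_1(\gamma a_i).\tag{5.3}$$

**(c) Making the differential homogeneous.**

We construct tame $K$-maps $\Phi_i=1+(\text{lower degree})$ on $C_i$, with $\Phi_{-1}=1$ and
$$d_0\Phi_i=\Phi_{i-1}d.$$
Suppose $\Phi_{i-1}$ is given. Then $\Phi_{i-1}d$ has leading term $d_0$ and takes values in $\ker d_0=\operatorname{im}d_0$. A differential operator from a free $S$-module lifts through any surjection of $S$-modules. Lift each lower component through $d_0$, and average over $K$. This gives $\Phi_i$.

The operators $\Phi_ia_i\Phi_i^{-1}$, together with $\omega(\Psi)$, commute with $d_0$. So do their components of degree zero. The Hopf trace formula in each degree gives
$$\operatorname{Tr}_q(\omega(\gamma\Psi))=\sum_i(-1)^i\operatorname{Tr}_q(\gamma\,\Phi_ia_i\Phi_i^{-1}).$$
Now let $q\to1$, and apply (5.2) and (5.3). ∎

### 5.4. Proof of Proposition C

The moment maps $\mu(w)=ww^\dagger\in\mathfrak g$ and $\mu'(w)=w^\dagger w\in\mathfrak g'$ satisfy
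$$\operatorname{tr}_{\mathbb R}\mu(w)^2=\operatorname{tr}_{\mathbb R}\mu'(w)^2.\tag{5.4}$$
Let $\Omega$ and $\Omega'$ be the Casimir elements for the trace forms. Weyl quantization of (5.4) gives $\omega(\Omega)=\omega(\Omega')+c$ for a constant $c$. Let $G_{\rm ell}$ be the open set of elliptic elements.

**Step 1. The Abel sum in Lemma 5.1 equals $C_\gamma(\Psi)$.**

For elliptic $\gamma$, every coset $\gamma g'K'$ satisfies $(*)$. Indeed, let $w$ be as in $(*)$. Then $\mu(w)$ commutes with $\gamma$, so the left side of (5.4) is at most $0$. Also $\mu'(w)\in\mathfrak p'$, so the right side is positive unless $\mu'(w)=0$. Hence $\mu'(w)=0$, and $w=0$ as in §2.4.

So the convolution of $\operatorname{ch}_W$ with $e$ is smooth near $G_{\rm ell}\cdot G'$. Thus $C_\gamma$ extends continuously to compactly supported distributions $\Psi$ with $\Psi=e\Psi e$.

Now take $\gamma\in K$ and $\Psi\in eR(G')e$. Restrict $j\mapsto\operatorname{ch}_W(j\gamma\Psi)$ to the circle that defines the grading of the Fock model. Up to a character, we obtain the Fourier series
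$$\sum_d\exp(id\theta)\operatorname{tr}\omega(\gamma\Psi)_{dd}.$$
This distribution is smooth near $\theta=0$. So it is Abel summable there to its value, which is $C_\gamma(\Psi)$.

**Step 2. Analyticity.**

Define a distribution $u$ on $G_{\rm ell}\times G'$ by
$$u(\gamma,\Psi)=O_\gamma(f_{e\Psi e})-C_\gamma(e\Psi e),$$
where $f_{e\Psi e}$ is a transfer. It is well defined by (F2) and §5.2.

The distribution $u$ is conjugation invariant in $\gamma$, and $K'$-finite in $g'$. It also satisfies $(\Omega-\Omega'-c)u=0$, because $\Omega f_\Psi$ is a transfer of $(\Omega'+c)\Psi$.

A characteristic covector $(\xi,\xi')$ of this system has $\xi$ in the compact Lie algebra $\mathfrak g_\gamma$, has $\xi'\in\mathfrak p'$, and satisfies $\operatorname{tr}\xi^2=\operatorname{tr}\xi'^2$. So it is zero. The system is elliptic with analytic coefficients, and hence $u$ is real analytic.

**Step 3. Vanishing.**

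Conjugating, assume $\gamma\in K$. Let $\Psi\in eR(G')e$, and let $f$ be as in Lemma 5.1. Choose an even $\alpha\in C_c^\infty(\mathbb R)$ with integral $1$. Put $m(x)=\int\alpha(t)\cosh(t\sqrt x)\,dt$, and set
$$f_\varepsilon=m(\varepsilon^2\Omega)f,\qquad\Psi_\varepsilon=m\big(\varepsilon^2(\Omega'+c)\big)\Psi.$$

The Casimir is an operator of Laplace type on homogeneous bundles over the symmetric space. By elliptic regularity and the finite propagation speed of the wave equation, $f_\varepsilon\in\mathcal H(G)$ and $\Psi_\varepsilon\in\mathcal H(G')$. As $\varepsilon\to0$ they converge to $f$ and $\Psi$, with bounded supports and fixed $K$- and $K'$-types.

If $\Omega$ acts on $\sigma$ by a scalar, then $\Omega'+c$ acts on $L_i(\sigma)$ by the same scalar. So $f_\varepsilon$ is a transfer of $\Psi_\varepsilon$. By Lemma 5.1 and Step 1,
$$u(\gamma,\Psi)=\lim_{\varepsilon\to0}\big(O_\gamma(f_\varepsilon)-C_\gamma(\Psi_\varepsilon)\big)=O_\gamma(f)-C_\gamma(\Psi)=0.$$

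Thus the analytic function $u(\gamma,\cdot)$ vanishes to infinite order along $K'$. Since $K'$ meets every component of $G'$, we get $u=0$. This proves Proposition C and completes the proof of Theorem 1. ∎

## 6. The conjecture in its original form

### Proof of Theorem 2

We descend the Witt tower of $V'$, with $\sigma=\pi^\vee$ fixed.

**High in the tower.** Let $F=\mathbb R$. For $V'$ of large Witt index, the Fock space is free over the $K'$-invariant polynomials, and these form the polynomial ring $S$. This is the classical separation of variables theorem; see [LM]. So $\omega$ is a projective $(\mathfrak g,K)$-module, and $L_i=0$ for $i>0$.

Let $F$ be $p$-adic, and consider the representations with the same cuspidal support as $\sigma$. In (3.1), the exponent of $\xi_j$ on $\mathrm{GL}_{k-j}$ grows with $n'$. So for large $n'$ the terms with $j<k$ contribute nothing, and Proposition A holds degree by degree.

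Cuspidal representations are projective, so $L_{>0}$ vanishes on the representations induced from this cuspidal support. Every irreducible representation with this support embeds in such an induced representation. Descending induction on $i$ gives $L_i(\sigma)=0$ for $i>0$.

**One step down.** Let $V''=X''\oplus V'\oplus X''^*$, where now $X''$ is a line. Assume $L_i''(\sigma)=0$ for $i>0$. We show that $L_i(\sigma)=0$ for $i>0$.

Evaluation at $0\in Y''=V$ gives an exact sequence of $G\times P''$-modules
$$0\to\omega''_+\to\omega''\to\chi\otimes\omega\to0,\qquad\chi(a)=|a|^{n/2}.\tag{6.1}$$
We have
$$\chi\,\delta_{P''}^{-1/2}(a)=|a|^{(n-n'-2\eta')/2}.$$
The rank hypothesis makes this exponent negative, except for $(\mathrm{Sp}_{2m},\mathrm O_{2m})$, where it is zero.

Let $P_1=M_1N_1\subset G$ be the stabilizer of an isotropic line. If there is no such line, the terms involving $P_1$ below are absent. By Casselman's criterion, the normalized exponents of $H_0(N_1,\sigma)$ have real part $\ge0$. They have real part $>0$ if $\sigma$ is square-integrable.

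*The $p$-adic case.* We have $(\omega_+'')_{N''}=R_1$. By (2.2), the normalized $\mathrm{GL}(X'')$-exponents of $H_*(G,R_1\otimes\sigma)$ are among those of $\sigma_{N_1}$. So they differ from $\chi\delta_{P''}^{-1/2}$. By (6.1), $L_i(\sigma)$ is then a direct summand of $L_i''(\sigma)_{N''}$, which vanishes for $i>0$.

*The real case.* We use a theorem of Hecht and Schmid [HS, Proposition 2.32]. For a Harish-Chandra module, every exponent of $H_j(\mathfrak n,-)$ with $j>0$ exceeds some exponent of $H_0(\mathfrak n,-)$ by a nonempty sum of roots of $\mathfrak n$. In particular, the bounds above hold for all of $H_*(\mathfrak n_1,\sigma)$.

Let $\mathfrak a$ be the Lie algebra of the positive scalars $t\in\mathrm{GL}(X'')$. For $\operatorname{Re}s\ge0$, put
$$\mathcal J_s(-)=H_*(\mathfrak a+\mathfrak n'',\ -\otimes\chi^{-1}t^s).$$

Let $\Sigma$ be the unit sphere of $V$. On polynomial multiples of $\varphi_0$ that vanish at $0$, consider the Mellin transform
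$$\varphi\mapsto\int_0^\infty\varphi(ty)\,t^{s}\,\frac{dt}t,\qquad y\in\Sigma.$$
For $\operatorname{Re}s\geq0$ it converges, and it identifies the $\mathfrak a$-homology with $\mathbb C[\Sigma]$, in degree zero. Indeed, the space in question is free over $U(\mathfrak a)$. Generators are $\|y\|^2\varphi_0$ and $p\,\varphi_0$, where $p$ runs over a basis of homogeneous harmonic polynomials of positive degree. Their transforms are nonzero multiples of the spherical harmonics.

The weights of $\mathfrak a$ on $\Lambda^*\mathfrak n''$ are nonnegative, so this applies to every term of the Koszul complex. Thus $\mathcal J_s(\omega_+'')$ is computed by $\Lambda^*\mathfrak n''\otimes\mathbb C[\Sigma]\otimes\omega$. Step 2 of §5.1, applied on the complex sphere, shows that it lies in degree zero and is parabolically induced from $P_1$.

By Shapiro's lemma and (2.2), its $G$-homology with coefficients in $\sigma$ vanishes unless $\chi\delta_{P''}^{-1/2}t^{-s}$ is a normalized exponent of $H_*(\mathfrak n_1,\sigma)$. The bounds above exclude this. Put $\Pi=L''_0(\sigma)$. Then (6.1) gives
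$$\mathcal J_s(\Pi)\cong H_*(\mathfrak a+\mathfrak n'',t^s)\otimes L_*(\sigma)\qquad(\operatorname{Re}s\ge0).\tag{6.2}$$

For $\operatorname{Re}s>0$ the right side is zero. So $H_0(\mathfrak n'',\Pi)$ has no exponent with real part below that of $\chi$. By Hecht–Schmid, $\chi$ does not occur in $H_j(\mathfrak n'',\Pi)$ for $j>0$. Hence $\mathcal J_0(\Pi)$ is concentrated in degrees $0$ and $1$.

At $s=0$, the right side of (6.2) is $L_i(\sigma)\oplus L_{i-1}(\sigma)$ in degree $i$. Therefore $L_i(\sigma)=0$ for $i>0$. ∎

**Remark.** Over $\mathbb R$, the big lift can also be defined using smooth vectors. For unitary $\pi$ and type I pairs the two definitions agree, so Theorem 2 proves the conjecture in either reading.

To see this, it suffices to extend the map $\omega\otimes\sigma\to L_0(\sigma)$ continuously to the smooth globalizations. High in the tower this is possible, since the algebraic big lift is irreducible [LM] and the smooth one is nonzero. To descend, extend the map $L_0''(\sigma)\to\chi\otimes L_0(\sigma)$ given by (6.1), using Frobenius reciprocity and the Casselman–Wallach theorem. Then restrict the composite to $\varphi_0\otimes\omega\otimes\sigma$.

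### Proof of Theorem 3

For this pair, $\omega$ is realized on functions on $\mathbb C^2$, on which $\mathrm{Sp}_2(\mathbb C)$ acts linearly. Evaluation at $0$ shows that the trivial representation occurs in the correspondence.

In the Grothendieck group of $\mathrm{Sp}_2(\mathbb C)=\mathrm{SL}_2(\mathbb C)$,
$$[\mathbf 1]=[(z\bar z)\rtimes1]-[(z/\bar z)\rtimes1].$$
By Theorem 1 and Proposition A, the Cauchy–Harish-Chandra integral of the trivial character is the function
$$z\bar z+(z\bar z)^{-1}-z/\bar z-\bar z/z$$
on $\mathrm{SO}_2(\mathbb C)=\mathbb C^\times$. Its coefficients have both signs, so it is not a scalar multiple of the character of any representation. ∎

## References

[AB] M. Atiyah, R. Bott, *A Lefschetz fixed point formula for elliptic complexes I*, Ann. of Math. 86 (1967).

[APS] J. Adams, D. Prasad, G. Savin, *Euler–Poincaré characteristic for the oscillator representation*, Progr. Math. 323 (2017).

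[Be] J. Bernstein, *Representations of p-adic groups*, Harvard lectures, notes by K. Rumelhart (1992).

[Bo] A. Bouaziz, *Sur les caractères des groupes de Lie réductifs non connexes*, J. Funct. Anal. 70 (1987).

[BP] F. Bernon, T. Przebinda, *Boundedness of the Cauchy Harish-Chandra integral* and *Normalization of the Cauchy Harish-Chandra integral*, J. Lie Theory 21 (2011); *The Cauchy Harish-Chandra integral and the invariant eigendistributions*, IMRN (2014).

[Ca] W. Casselman, *Characters and Jacquet modules*, Math. Ann. 230 (1977).

[CD] L. Clozel, P. Delorme, *Le théorème de Paley–Wiener invariant pour les groupes de Lie réductifs II*, Ann. Sci. ENS 23 (1990).

[Cl] L. Clozel, *Characters of non-connected, reductive p-adic groups*, Canad. J. Math. 39 (1987).

[CZ] R. Chen, J. Zou, *Big theta equals small theta generically*, arXiv:2309.06343.

[Da] J.-F. Dat, *On the $K_0$ of a p-adic group*, Invent. Math. 140 (2000).

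[DM] P. Delorme, P. Mezo, *A twisted invariant Paley–Wiener theorem for real reductive groups*, Duke Math. J. 144 (2008).

[Dr] J. Droschl, *Higher theta lifts via BGG resolutions*, arXiv:2611.07090.

[GX] Z. Geng, H. Xue, *Casselman–Wallach property for homological theta lifting*, arXiv:2601.14832.

[Ho] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).

[HS] H. Hecht, W. Schmid, *Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules*, Acta Math. 151 (1983).

[Ka] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).

[KR] R. Kottwitz, J. Rogawski, *The distributions in the invariant trace formula are supported on characters*, Canad. J. Math. 52 (2000).

[Ku] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).

[Li] W.-W. Li, *La formule des traces pour les revêtements de groupes réductifs connexes*, II: Ann. Sci. ENS 45 (2012); IV: Ann. Inst. Fourier 64 (2014).

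[LM] H. Y. Loke, J. Ma, *Invariants and K-spectrums of local theta lifts*, Compos. Math. 151 (2015).

[LP1] H. Y. Loke, T. Przebinda, *A Cauchy–Harish-Chandra integral for a dual pair over a p-adic field, the definition and a conjecture*, arXiv:2303.02192.

[LP2] H. Y. Loke, T. Przebinda, *The character correspondence in the stable range over a p-adic field*, arXiv:2207.07298.

[Me] A. Merino, *Transfer of characters for discrete series representations of the unitary groups in the equal rank case via the Cauchy–Harish-Chandra integral*, arXiv:2101.02063.

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291 (1987).

[P1] T. Przebinda, *A Cauchy Harish-Chandra integral, for a real reductive dual pair*, Invent. Math. 141 (2000).

[P2] T. Przebinda, *The character and the wave front set correspondence in the stable range*, J. Funct. Anal. 274 (2018).

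[T] T. Thomas, *The character of the Weil representation*, J. London Math. Soc. 77 (2008).
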